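\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{Question}[theorem]{Question}

\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cc}{\mathfrak c}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\einf}{ess\,inf}
\DeclareMathOperator*{\esup}{ess\,sup}

\title{On the Lipschitz structure of $\ell_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
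We prove, in $\mathsf{ZFC}$, that $\ell_\infty$ is not determined by its Lipschitz structure. It is Lipschitz isomorphic to $L_\infty(\{0,1\}^{\cc})$, which does not even embed linearly into it. More generally, an infinite dimensional injective Banach space is Lipschitz isomorphic to $\ell_\infty$ as soon as it coarsely embeds into $\ell_\infty$. We deduce that injectivity is not a Lipschitz invariant, and that no dual space containing $c_0$ is determined by its Lipschitz structure. Finally, using an interlacing argument, we classify the spaces $\ell_\infty(\lambda,L_\infty(\{0,1\}^\kappa))$, for infinite cardinals $\lambda$ and $\kappa$, up to Lipschitz, uniform and coarse equivalence.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Banach space $X$ is \emph{determined by its Lipschitz structure} if every Banach space Lipschitz isomorphic to $X$ is linearly isomorphic to $X$. This paper answers the following question. \emph{Is $\ell_\infty$ determined by its Lipschitz structure?} As far as we know it has been open, and so has its counterpart for uniform homeomorphisms.

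Deciding this property for the classical spaces is one of the basic tasks of nonlinear Banach space theory; see \cite{BL} for background. Heinrich and Mankiewicz \cite{HM} established it for $\ell_p$ and $L_p$, $1<p<\infty$, and Godefroy, Kalton and Lancien \cite{GKL} for $c_0$. The first Lipschitz isomorphic spaces which are not linearly isomorphic were found by Aharoni and Lindenstrauss \cite{AL}. Godefroy and Kalton \cite{GK} obtained many more from Lipschitz-free spaces. These examples are nonseparable. Separable ones were constructed very recently \cite{O}; see also \cite{T}.

The space $\ell_\infty$ is closely tied to the first of these examples. Aharoni and Lindenstrauss observed that if a quotient map $q:X\to Z$ has a Lipschitz right inverse, then $X$ is Lipschitz isomorphic to $\ker q\oplus Z$. They built such a right inverse for the map $\ell_\infty\to\ell_\infty/c_0$ over a copy of $c_0(\cc)$ in the quotient, where $\cc=2^{\aleph_0}$. A Lipschitz right inverse on the whole quotient would have answered our question in the negative. However, Kalton \cite{K2} showed, by an interlacing argument on $\omega_1$, that $\ell_\infty/c_0$ does not uniformly embed into $\ell_\infty$.

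We use a different quotient. Write $L(\kappa)$ for the $L_\infty$ space of the product measure on $\{0,1\}^\kappa$. Our main result is that \emph{$\ell_\infty$ is Lipschitz isomorphic to $L(\kappa)$ for every infinite $\kappa\le\cc$} (Theorem \ref{main}). For uncountable $\kappa$ these two spaces are not linearly isomorphic, as Rosenthal showed \cite{R1}.

The proof rests on the gap between two chain conditions. There is no sequence of finitely additive probabilities on the measure algebra of $\{0,1\}^{\cc}$ such that every nonzero element has mass at least some fixed $\delta>0$ for one of them. This rules out a linear embedding of $L(\cc)$ into $\ell_\infty$. On the other hand, it is known that the sets of positive measure fall into countably many families $\cL_n$, in each of which any two members meet \cite{DS}. Such a family carries a nonlinear substitute for an average, namely
\[
\sigma_n(f)=\sup_{A\in\cL_n}\ \einf_A f,
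\]
and $f\mapsto(\sigma_n(f))_n$ is an isometry of $L(\cc)$ into $\ell_\infty$ (Theorem \ref{isometry}). We then reverse the usual order of the construction. The section is chosen first, and the injectivity of $L(\cc)$ supplies a linear quotient map to match it.

This last step applies to any injective space. It shows that \emph{an infinite dimensional injective space is Lipschitz isomorphic to $\ell_\infty$ if and only if it coarsely embeds into $\ell_\infty$} (Theorem \ref{injective}). The kernel of the quotient map gives examples of another kind. \emph{There is a subspace of $\ell_\infty$ which is Lipschitz isomorphic to $\ell_\infty$ and is not injective}, and \emph{no dual space containing $c_0$ is determined by its Lipschitz structure} (Section \ref{duals}).

In the last part of the paper we determine how much the metric does remember. Kalton's interlacing argument \cite{K1,K2}, carried out with order limits, shows that it detects the largest size of a disjoint family of sets of positive measure (Section \ref{interlacing}). A randomized form of the isometry above shows that in the homogeneous case the only other invariant is cardinality. Thus \emph{the pair $(\lambda,\kappa^\lambda)$ is a complete invariant of $\ell_\infty(\lambda,L(\kappa))$ for Lipschitz, uniform and coarse equivalence} (Theorem \ref{classification}). In particular, \emph{infinite dimensional $L_\infty$ spaces of $\sigma$-finite measures are Lipschitz isomorphic exactly when they have the same cardinality} (Corollary \ref{sigmafinite}).

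\section{Preliminaries}

\subsection{Embeddings and isomorphisms}

All Banach spaces are real, and finite direct sums carry the maximum norm. We write $\ell_\infty(I,X)$ for the space of bounded functions from a set $I$ into $X$. We write $X\approx Y$ if $X$ and $Y$ are linearly isomorphic. We write $X\sim Y$ if they are \emph{Lipschitz isomorphic}, that is, if some bijection between them is Lipschitz together with its inverse. Isometries are not assumed to be linear or onto.

For a map $\phi:X\to Y$ and $t>0$ put
\begin{align*}
\rho_\phi(t)&=\inf\{\|\phi(x)-\phi(x')\|:\|x-x'\|\ge t\},\\
\omega_\phi(t)&=\sup\{\|\phi(x)-\phi(x')\|:\|x-x'\|\le t\}.
\end{align*}
The map is a \emph{coarse embedding} if $\omega_\phi$ is finite and $\rho_\phi(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\rho_\phi$ is positive and $\omega_\phi(t)\to0$ as $t\to0$. In either case it is bounded on bounded sets. It is a \emph{Lipschitz embedding} if it is a Lipschitz isomorphism onto its range.

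The next two facts are used for the general statements, but not for Theorem \ref{main}.

\begin{fact}[Kalton \cite{K2}]\label{kalton}
A Banach space which coarsely or uniformly embeds into $\ell_\infty$ admits a Lipschitz embedding into $\ell_\infty$.
\end{fact}

\begin{fact}[Figiel \cite{F}]\label{figiel}
Let $\sigma:Z\to X$ be an isometry between Banach spaces with $\sigma(0)=0$. There is a linear operator $q$ of norm at most one from the closed span of $\sigma(Z)$ to $Z$ such that $q\circ\sigma=\mathrm{id}_Z$.
\end{fact}

\subsection{Injective spaces and product measures}

A Banach space $Z$ is \emph{injective} if every bounded operator into $Z$ from a subspace of a Banach space extends to a bounded operator on the whole space. If $\nu$ is a probability measure, then $L_\infty(\nu)$ is an order complete lattice and operators into it extend with the same norm (see \cite[Section 4.3]{AK}). Both properties pass to $\ell_\infty(I,L_\infty(\nu))$.

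Since $\ell_\infty$ is injective and isomorphic to its square,
\begin{equation}\label{absorb}
X\approx X\oplus\ell_\infty\quad\text{whenever $X$ contains a linear copy of $\ell_\infty$.}
\end{equation}
By a theorem of Rosenthal \cite{R2}, every infinite dimensional injective space contains such a copy. For an $L_\infty$ space one simply takes the functions which are constant on each piece of a countably infinite partition into sets of positive measure.

For an infinite set $\Theta$, let $\mu_\Theta$ be the fair coin tossing measure on the product $\sigma$-algebra of $\{0,1\}^\Theta$, and put $L(\Theta)=L_\infty(\mu_\Theta)$. We write $\mu$ when $\Theta$ is understood. Every measurable function depends on countably many coordinates. Every measurable set can be approximated in measure by sets depending on finitely many coordinates.

\subsection{Lipschitz sections}

The first assertion below is the observation of Aharoni and Lindenstrauss \cite{AL}. The second is Pe\l czy\'nski's decomposition method.

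\begin{lemma}\label{split}
Let $q:X\to Z$ be a bounded linear operator with kernel $Y$. Suppose that $\sigma:Z\to X$ is Lipschitz, $\sigma(0)=0$ and $q\circ\sigma=\mathrm{id}_Z$. Then $X\sim Y\oplus Z$. If in addition $X\approx\ell_\infty(\N,X)$, then
\[
X\sim X\oplus Y\qquad\text{and}\qquad X\sim X\oplus Z.
\]
\end{lemma}

\begin{proof}
The maps $x\mapsto(x-\sigma(qx),qx)$ and $(y,z)\mapsto y+\sigma(z)$ are Lipschitz, mutually inverse, and fix the origin. This proves the first assertion. Applying them in every coordinate gives
\[
X\approx\ell_\infty(\N,X)\sim\ell_\infty(\N,Y)\oplus\ell_\infty(\N,Z).
\]
The space on the right is linearly isometric to its direct sum with $Y$, and to its direct sum with $Z$.
\end{proof}

\section{Isometric embedding of \texorpdfstring{$L(\cc)$ into $\ell_\infty$}{L(c) into l-infinity}}

Call a family of measurable sets \emph{linked} if $\mu(A\cap A')>0$ for all members $A,A'$. We need the known fact that the sets of positive measure in $\{0,1\}^{\cc}$ form a countable union of linked families; see Dow and Stepr\=ans \cite{DS} for a stronger result. We prove it in a form that can be used again in Section \ref{section-class}.

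\begin{definition}
A \emph{pattern} is a pair $p=(m,D)$ with $m\in\N$ and $\emptyset\ne D\subseteq\{0,1\}^m$. Put $\delta_p=2^{-m}|D|$. For a tuple $\vec\xi=(\xi_1,\dots,\xi_m)$ of distinct elements of $\Theta$, let
\[
D(\vec\xi)=\{t\in\{0,1\}^\Theta:(t_{\xi_1},\dots,t_{\xi_m})\in D\}.
\]
We say that $(p,\vec\xi)$ \emph{describes} a measurable set $A$ if
\[
\mu\big(D(\vec\xi)\setminus A\big)<\delta_p^2/2.
\]
Two such tuples $\vec\xi$ and $\vec\eta$ are \emph{compatible} if $\xi_i=\eta_j$ implies $i=j$.
\end{definition}

There are countably many patterns. Since $\mu(D(\vec\xi))=\delta_p$, a set which has a description has positive measure.

\begin{lemma}\label{patterns}
Let $\Theta$ be an infinite set.

(i) Every subset of $\{0,1\}^\Theta$ of positive measure has a description.

(ii) If $(p,\vec\xi)$ describes $A$, $(p,\vec\eta)$ describes $A'$, and $\vec\xi,\vec\eta$ are compatible, then $\mu(A\cap A')>0$.
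\end{lemma}

\begin{proof}
(i) Let $a=\mu(A)>0$. Choose a set $C$ depending on finitely many coordinates with $\mu(A\triangle C)<a^2/8$. Then $\mu(C)>a/2$, so $C=D(\vec\xi)$ for some pattern $p=(m,D)$ with $\delta_p>a/2$. Hence $\mu(C\setminus A)<a^2/8<\delta_p^2/2$.

(ii) Let $p=(m,D)$ and $J=\{j\le m:\xi_j=\eta_j\}$. By compatibility, the three sets
\[
\{\xi_j:j\in J\},\qquad\{\xi_j:j\notin J\},\qquad\{\eta_j:j\notin J\}
\]
are pairwise disjoint. For $u\in\{0,1\}^J$, let $h(u)$ be the proportion of the extensions of $u$ to $\{1,\dots,m\}$ which lie in $D$. Given that the common coordinates take the value $u$, the events $D(\vec\xi)$ and $D(\vec\eta)$ are independent and each has probability $h(u)$. Therefore
\[
\mu\big(D(\vec\xi)\cap D(\vec\eta)\big)=2^{-|J|}\sum_u h(u)^2\ge\Big(2^{-|J|}\sum_u h(u)\Big)^2=\delta_p^2.
\]
The part of this intersection outside $A\cap A'$ has measure less than $\delta_p^2$.
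\end{proof}

The functionals in the next proof are those used in topology to extend a continuous function to the space of maximal linked systems (cf.\ \cite{V}).

\begin{theorem}\label{isometry}
If $\aleph_0\le\kappa\le\cc$, then $L(\kappa)$ embeds isometrically into $\ell_\infty$.
\end{theorem}

\begin{proof}
We may index the coordinates by a set $\Theta\subseteq\R$. Fix a pattern $p=(m,D)$ and pairwise disjoint open intervals $U_1,\dots,U_m$ with rational endpoints. Consider the sets which are described by $(p,\vec\xi)$ for some $\vec\xi$ with $\xi_j\in U_j$ for all $j$. Any two such tuples are compatible, so this family is linked by Lemma \ref{patterns}(ii). List the nonempty families obtained in this way as $(\cL_n)_{n\in\N}$. By Lemma \ref{patterns}(i), every set of positive measure belongs to one of them.

For $f\in L(\Theta)$ put
\[
\sigma_n(f)=\sup_{A\in\cL_n}\ \einf_A f.
\]
The function $\sigma_n$ is order preserving, vanishes at $0$, and satisfies $\sigma_n(f+c)=\sigma_n(f)+c$ for constants $c$. Since $f\le g+\|f-g\|$ for all $f$ and $g$, it is $1$-Lipschitz. Hence $\sigma=(\sigma_n)_n$ is a $1$-Lipschitz map into $\ell_\infty$.

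If $A,A'\in\cL_n$, then $\mu(A\cap A')>0$, and so $\einf_{A'}f\le\esup_Af$. It follows that
\begin{equation}\label{sandwich}
\einf_A f\le\sigma_n(f)\le\esup_A f\qquad\text{for every }A\in\cL_n.
\end{equation}

Now let $f,g\in L(\Theta)$ and $\ep>0$. The set where $|f-g|>\|f-g\|-\ep$ has positive measure. Dividing it into finitely many pieces according to the values of $f$ and $g$, we find a subset $A$ of positive measure on which both functions have oscillation at most $\ep$. Choose $n$ with $A\in\cL_n$. By \eqref{sandwich}, we have $|\sigma_n(f)-f|\le\ep$ and $|\sigma_n(g)-g|\le\ep$ almost everywhere on $A$. Thus
\[
|\sigma_n(f)-\sigma_n(g)|\ge\|f-g\|-3\ep,
\]
and $\sigma$ is an isometry.
\end{proof}

A separable space which embeds isometrically into a Banach space also embeds into it linearly \cite{GK}. Here the situation is different. The following is known from Rosenthal's work \cite{R1}, and we include a direct proof.

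\begin{prop}\label{nolinear}
If $\kappa$ is uncountable, then $L(\kappa)$ is not linearly isomorphic to a subspace of $\ell_\infty$.
\end{prop}

\begin{proof}
Let $T:L(\kappa)\to\ell_\infty$ be linear with $\|T\|\le1$. For $n\ge1$, the set function $\nu_n(A)=(T\one_A)(n)$ is finitely additive, vanishes on null sets, and has total variation at most one. By the Yosida--Hewitt theorem \cite{YH},
\[
|\nu_n|=h_n\mu+\tau_n,
\]
where $0\le h_n\in L_1(\mu)$, and $\tau_n\ge0$ is finitely additive and is carried by sets of arbitrarily small $\mu$-measure. Choose $S_n$ with $\mu(S_n)<2^{-n-1}$ whose complement is $\tau_n$-null. Put $S=\bigcup_nS_n$, so that $\mu(S)\le1/2$.

The set $S$ and all the functions $h_n$ depend on a single countable set of coordinates. Given $m\in\N$, choose $m$ coordinates outside this set, and let $B$ be the event that they all equal $0$. Put $A=B\setminus S$. By independence, $\mu(A)=2^{-m}(1-\mu(S))>0$, and for every $n$,
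\[
|\nu_n(A)|\le\int_Bh_n\,d\mu=2^{-m}\int h_n\,d\mu\le2^{-m}.
\]
So $\|\one_A\|=1$ and $\|T\one_A\|\le2^{-m}$. Hence $T$ is not bounded below.
\end{proof}

\section{Injective spaces Lipschitz isomorphic to \texorpdfstring{$\ell_\infty$}{l-infinity}}

To apply Lemma \ref{split} we need an embedding whose inverse extends to a bounded linear map. For an isometry this is Fact \ref{figiel}. When the target is $\ell_\infty$, any Lipschitz embedding can be replaced by one with this property. This is a form of Kalton's observation \cite{K2} that the Lipschitz-free space over $\ell_\infty$ embeds linearly into $\ell_\infty$.

\begin{lemma}\label{linearize}
Suppose that a Banach space $Z$ admits a Lipschitz embedding into $\ell_\infty$. Then there is a Lipschitz map $\sigma:Z\to\ell_\infty$ with $\sigma(0)=0$ such that
\begin{equation}\label{dominate}
\Big\|\sum_{i=1}^mt_iz_i\Big\|\le\Big\|\sum_{i=1}^mt_i\sigma(z_i)\Big\|
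\end{equation}
for all $m\in\N$, $z_1,\dots,z_m\in Z$ and $t_1,\dots,t_m\in\R$.
\end{lemma}

\begin{proof}
After translating and rescaling, we have a map $\phi:Z\to\ell_\infty$ with $\phi(0)=0$ and
\[
\|z-z'\|\le\|\phi(z)-\phi(z')\|\le K\|z-z'\|.
\]
Let $P_N:\ell_\infty\to\R^N$ be the restriction to the first $N$ coordinates. Let $\cG$ be the set of all functions on $\ell_\infty$ of the form
\[
g(u)=\min_{0\le j\le m}\big(a_j+\|P_Nu-v_j\|_\infty\big),
\]
with $m,N\in\N$, $a_j\in\Q$ and $v_j\in\Q^N$. This set is countable and its members are $1$-Lipschitz. Hence
\[
\sigma(z)=\big(g(\phi(z))-g(0)\big)_{g\in\cG}
\]
defines a $K$-Lipschitz map into $\ell_\infty(\cG)=\ell_\infty$ with $\sigma(0)=0$.

Fix $z_1,\dots,z_m$ and $t_1,\dots,t_m$, and put $z_0=0$. Choose $z^*\in Z^*$ with $\|z^*\|\le1$ and $z^*(\sum t_iz_i)=\|\sum t_iz_i\|$. Given $\ep>0$, take $N$ so large that
\[
\|P_N\phi(z_i)-P_N\phi(z_j)\|_\infty\ge\|z_i-z_j\|-\ep\qquad(0\le i,j\le m).
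\]
Choose $a_j\in\Q$ within $\ep$ of $z^*(z_j)$, and $v_j\in\Q^N$ within $\ep$ of $P_N\phi(z_j)$. Let $g\in\cG$ be the function given by these data. For all $i$ and $j$,
\[
a_j+\|P_N\phi(z_i)-v_j\|_\infty\ge z^*(z_j)+\|z_i-z_j\|-3\ep\ge z^*(z_i)-3\ep,
\]
and for $j=i$ the left side is at most $z^*(z_i)+2\ep$. Thus $|g(\phi(z_i))-z^*(z_i)|\le3\ep$ for $0\le i\le m$. In particular $|g(0)|\le3\ep$. So the $g$-th coordinate of $\sum t_i\sigma(z_i)$ differs from $\|\sum t_iz_i\|$ by at most $6\ep\sum|t_i|$. Letting $\ep\to0$ gives \eqref{dominate}.
\end{proof}

\begin{theorem}\label{injective}
For an infinite dimensional injective Banach space $Z$, the following are equivalent.
\begin{enumerate}
\item[(i)] $Z$ coarsely or uniformly embeds into $\ell_\infty$.
\item[(ii)] $Z$ admits a Lipschitz embedding into $\ell_\infty$.
\item[(iii)] There are a bounded linear operator $q:\ell_\infty\to Z$ and a Lipschitz map $\sigma:Z\to\ell_\infty$ with $\sigma(0)=0$ and $q\circ\sigma=\mathrm{id}_Z$.
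\item[(iv)] $Z$ is Lipschitz isomorphic to $\ell_\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (iv)$\Rightarrow$(i) is trivial, and (i)$\Rightarrow$(ii) is Fact \ref{kalton}.

Assume (ii), and take $\sigma$ from Lemma \ref{linearize}. By \eqref{dominate}, the rule $\sum t_i\sigma(z_i)\mapsto\sum t_iz_i$ is a well defined linear operator of norm at most one on the span of $\sigma(Z)$. As $Z$ is injective, it extends to a bounded operator $q:\ell_\infty\to Z$. This gives (iii).

Assume (iii). By Lemma \ref{split} we have $\ell_\infty\sim\ell_\infty\oplus Z$. Since $Z$ contains a linear copy of $\ell_\infty$, \eqref{absorb} gives $\ell_\infty\oplus Z\approx Z$. This proves (iv).
\end{proof}

We can now answer the question from the introduction.

\begin{theorem}\label{main}
Let $\aleph_0\le\kappa\le\cc$. Then $L_\infty(\{0,1\}^\kappa)$ is Lipschitz isomorphic to $\ell_\infty$. If $\kappa$ is uncountable, it is not linearly isomorphic to a subspace of $\ell_\infty$. In particular, $\ell_\infty$ is not determined by its Lipschitz structure, nor by its uniform or coarse structure.
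\end{theorem}

\begin{proof}
The space $L(\kappa)$ is injective, and by Theorem \ref{isometry} it satisfies condition (ii) of Theorem \ref{injective}. The second assertion is Proposition \ref{nolinear}.
\end{proof}

The theorem holds for complex scalars as well, since the complex spaces are real-linearly isomorphic to the squares of the real ones.

\begin{remark}\label{CK}
Call a compact Hausdorff space $K$ \emph{$\sigma$-linked} if its nonempty open sets form a countable union of families of pairwise intersecting sets. The proof of Theorem \ref{isometry}, with open sets in place of sets of positive measure, embeds $C(K)$ isometrically into $\ell_\infty$ for every such $K$. If $K$ is also infinite and extremally disconnected, then $C(K)$ is injective \cite[Section 4.3]{AK}, and hence $C(K)\sim\ell_\infty$.

Conversely, suppose that $C(K)$ embeds into $\ell_\infty$ with distortion less than $2$, say by a $1$-Lipschitz map $\sigma=(\sigma_n)$ with $\|\sigma(f)-\sigma(g)\|>\frac12\|f-g\|$ for $f\ne g$. For each nonempty open set $U$, choose a function $f_U$ of norm one vanishing off $U$. Then choose $n\in\N$ and a sign $\theta$ with
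\[
\theta\big(\sigma_n(f_U)-\sigma_n(-f_U)\big)>1.
\]
If $U$ and $V$ receive the same pair $(n,\theta)$, adding their inequalities gives $2<2\|f_U+f_V\|$, so $U$ meets $V$. Hence $K$ is $\sigma$-linked.
\end{remark}

\section{Applications to injectivity and dual spaces}\label{duals}

Both spaces in Theorem \ref{main} are injective duals. The kernel of the quotient map is neither. We prove this with the averaging argument that goes back to Lindenstrauss \cite{L}; see also \cite[Chapter 7]{BL}.

\begin{theorem}\label{kernel}
There is a closed subspace $Y$ of $\ell_\infty$ with the following properties.

(i) $X\sim X\oplus Y$ for every Banach space $X$ containing a linear copy of $\ell_\infty$.

(ii) $Y$ is not linearly isomorphic to a complemented subspace of a dual space.
\end{theorem}

\begin{proof}
Take $q$ and $\sigma$ as in Theorem \ref{injective}(iii) for $Z=L(\cc)$, and let $Y=\ker q$. By \eqref{absorb} and Lemma \ref{split},
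\[
X\approx X\oplus\ell_\infty\sim X\oplus\ell_\infty\oplus Y\approx X\oplus Y,
\]
which is (i).

Suppose that (ii) fails. Then there are a Banach space $W$ and bounded operators $J:Y\to W^*$ and $P:W^*\to Y$ with $PJ=\mathrm{id}_Y$. The map $r(u)=u-\sigma(qu)$ from $\ell_\infty$ to $Y$ is Lipschitz, and $r(u+y)=r(u)+y$ for $y\in Y$. Let $M$ be an invariant mean on the additive group of $\ell_\infty$. Define $R:\ell_\infty\to W^*$ by
\[
\langle Rx,w\rangle=M\Big(u\mapsto\big\langle J\big(r(u+x)-r(u)\big),w\big\rangle\Big),\qquad w\in W.
\]
The invariance of $M$ makes $R$ additive, and $\|Rx\|\le\|J\|\operatorname{Lip}(r)\|x\|$. So $R$ is a bounded linear operator. It agrees with $J$ on $Y$, so $PR$ is a projection of $\ell_\infty$ onto $Y$. Then $q$ maps the kernel of $PR$ isomorphically onto $L(\cc)$, contradicting Proposition \ref{nolinear}.
\end{proof}

\begin{corollary}
There is a closed subspace of $\ell_\infty$ which is Lipschitz isomorphic to $\ell_\infty$ and is not complemented in its bidual. In particular, injectivity is not preserved by Lipschitz isomorphisms.
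\end{corollary}

\begin{proof}
Take $\ell_\infty\oplus Y\subseteq\ell_\infty\oplus\ell_\infty=\ell_\infty$.
\end{proof}

By the Bessaga--Pe\l czy\'nski theorem, a dual space containing $c_0$ contains $\ell_\infty$. So Theorem \ref{kernel} also gives the following.

\begin{corollary}
Every dual Banach space containing a linear copy of $c_0$ is Lipschitz isomorphic to a Banach space which is not linearly isomorphic to a dual. In particular, it is not determined by its Lipschitz structure.
\end{corollary}

This applies, for example, to $L_\infty[0,1]$, to $\ell_\infty(\Gamma)$ for every infinite set $\Gamma$, and to the space of bounded operators on $\ell_2$.

\section{Non-embedding of long interlacing graphs into \texorpdfstring{$L_\infty$}{L-infinity} spaces}\label{interlacing}

We turn to obstructions. Fix an infinite cardinal $\lambda$ and a probability measure $\nu$, and let
\[
X=\ell_\infty(\lambda,L_\infty(\nu)).
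\]
We will show that $\ell_\infty(\lambda^+)$ does not embed into $X$, however large $L_\infty(\nu)$ is. For $X=\ell_\infty$ this is due to Kalton \cite{K2}. We follow his scheme of iterated limits from \cite{K1}, taking the limits in the order of $X$.

For a bounded family $(g_\alpha)$ in $X$, defined for all sufficiently large $\alpha<\lambda^+$, put
\[
\limsup_\alpha g_\alpha=\inf_\gamma\sup_{\alpha\ge\gamma}g_\alpha,\qquad
\liminf_\alpha g_\alpha=\sup_\gamma\inf_{\alpha\ge\gamma}g_\alpha.
\]
These exist because $X$ is order complete.

\begin{lemma}\label{stabilize}
For all sufficiently large $\beta<\lambda^+$ we have $\liminf_\alpha g_\alpha\le g_\beta\le\limsup_\alpha g_\alpha$.
\end{lemma}

\begin{proof}
The elements $u_\gamma=\sup_{\alpha\ge\gamma}g_\alpha$ decrease with $\gamma$. Fix $i<\lambda$. The real numbers $\int u_\gamma(i)\,d\nu$ decrease, so they are eventually constant, because $\lambda^+$ has uncountable cofinality. Hence $u_\gamma(i)$ itself is constant from some $\gamma_i<\lambda^+$ on. By the regularity of $\lambda^+$, we have $\gamma^*=\sup_i\gamma_i<\lambda^+$. For $\beta\ge\gamma^*$ we get $g_\beta\le u_{\gamma^*}=\limsup_\alpha g_\alpha$. The other inequality follows by changing signs.
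\end{proof}

Let $[\lambda^+]^k$ be the set of increasing $k$-tuples from $\lambda^+$. We say that $\vec\alpha$ \emph{interlaces} $\vec\beta$ if $\alpha_1<\beta_1<\dots<\alpha_k<\beta_k$, and we write $\vec\alpha<\vec\beta$ if $\alpha_k<\beta_1$.

\begin{prop}\label{concentration}
Let $\phi:[\lambda^+]^k\to X$ be bounded, and suppose that $\|\phi(\vec\alpha)-\phi(\vec\beta)\|\le K$ whenever $\vec\alpha$ interlaces $\vec\beta$. Then there are $\vec\alpha<\vec\beta$ with $\|\phi(\vec\alpha)-\phi(\vec\beta)\|\le K$.
\end{prop}

\begin{proof}
Put $\phi^+=\phi^-=\phi$ on $k$-tuples. For $j=k,\dots,1$ define
\begin{align*}
\phi^+(\alpha_1,\dots,\alpha_{j-1})&=\limsup_{\alpha_j}\phi^+(\alpha_1,\dots,\alpha_j),\\
\phi^-(\alpha_1,\dots,\alpha_{j-1})&=\liminf_{\alpha_j}\phi^-(\alpha_1,\dots,\alpha_j).
\end{align*}
We claim that for $0\le j\le k$ and $\alpha_1<\beta_1<\dots<\alpha_j<\beta_j$,
\begin{equation}\label{gap}
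\phi^+(\alpha_1,\dots,\alpha_j)\le\phi^-(\beta_1,\dots,\beta_j)+K\one.
\end{equation}
For $j=k$ this is the hypothesis. To pass from $j$ to $j-1$, first take the lower limit in $\beta_j$, and then the upper limit in $\alpha_j$. The case $j=0$ reads $\phi^+(\emptyset)\le\phi^-(\emptyset)+K\one$.

By Lemma \ref{stabilize}, if $\alpha_1<\dots<\alpha_k$ are chosen one after another, each sufficiently large, then
\[
\phi^-(\emptyset)\le\phi^-(\alpha_1)\le\dots\le\phi(\vec\alpha)\le\dots\le\phi^+(\alpha_1)\le\phi^+(\emptyset).
\]
Choose $\vec\alpha$ in this way, and then $\vec\beta$ in the same way with $\beta_1>\alpha_k$. Both $\phi(\vec\alpha)$ and $\phi(\vec\beta)$ lie between $\phi^-(\emptyset)$ and $\phi^-(\emptyset)+K\one$, so their distance is at most $K$.
\end{proof}

\begin{theorem}\label{cellularity}
The space $\ell_\infty(\lambda^+)$ embeds neither coarsely nor uniformly into $\ell_\infty(\lambda,L_\infty(\nu))$.
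\end{theorem}

\begin{proof}
For $\vec\alpha\in[\lambda^+]^k$ let $s(\vec\alpha)=\sum_{j=1}^k\one_{[0,\alpha_j]}\in\ell_\infty(\lambda^+)$. Then $\|s(\vec\alpha)-s(\vec\beta)\|$ equals $1$ if $\vec\alpha$ interlaces $\vec\beta$, and equals $k$ if $\vec\alpha<\vec\beta$.

Suppose that $\Phi$ is a coarse or uniform embedding. Applying Proposition \ref{concentration} to $\vec\alpha\mapsto\Phi(t\,s(\vec\alpha))$ gives
\[
\rho_\Phi(kt)\le\omega_\Phi(t)\qquad\text{for all }k\in\N\text{ and }t>0.
\]
In the coarse case take $t=1$, and in the uniform case take $t=1/k$. Letting $k\to\infty$ gives a contradiction.
\end{proof}

\section{Classification of homogeneous \texorpdfstring{$L_\infty$}{L-infinity} spaces}\label{section-class}

For infinite cardinals $\lambda$ and $\kappa$ put
\[
E(\lambda,\kappa)=\ell_\infty(\lambda,L(\kappa)).
\]
This is the $L_\infty$ space of a disjoint union of $\lambda$ copies of $\{0,1\}^\kappa$. An element of $L(\kappa)$ is a Borel function of countably many coordinates, so $\kappa\le|L(\kappa)|\le\kappa^{\aleph_0}$. Hence $|E(\lambda,\kappa)|=\kappa^\lambda$.

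\begin{theorem}\label{classification}
Let $X=E(\lambda,\kappa)$ and $X'=E(\lambda',\kappa')$, where all four cardinals are infinite.

(i) If $\lambda\le\lambda'$ and $\kappa\le(\kappa')^{\lambda'}$, then $X$ embeds isometrically into $X'$. Otherwise $X$ embeds into $X'$ neither coarsely nor uniformly.

(ii) If $\lambda=\lambda'$ and $\kappa^\lambda=(\kappa')^{\lambda'}$, then $X$ and $X'$ are Lipschitz isomorphic. Otherwise they are neither coarsely equivalent nor uniformly homeomorphic.
\end{theorem}

\subsection{Random linked families}

In Theorem \ref{isometry}, compatibility was enforced by labelling the coordinates with rational intervals. When there are more coordinates, we choose the labels at random.

\begin{prop}\label{random}
For infinite $\lambda$ and $\kappa$, the space $L(\kappa^\lambda)$ embeds isometrically into $E(\lambda,\kappa)$ by a map fixing the origin.
\end{prop}

\begin{proof}
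Let $\Theta$ be the set of functions from $\lambda$ to $\kappa$. Let $F$ be a nonempty finite subset of $\lambda$. The set $\kappa^F$ of functions from $F$ to $\kappa$ has cardinality $\kappa$. So on $(\{0,1\}^\kappa,\mu_\kappa)$ there are independent random variables $(\zeta_s)_{s\in\kappa^F}$, each taking the value $j\ge1$ with probability $2^{-j}$. For a tuple $\vec\xi=(\xi_1,\dots,\xi_m)$ of distinct elements of $\Theta$, put
\[
G(F,\vec\xi)=\{\zeta_{\xi_j|_F}=j\ \text{ for all }j\le m\}\subseteq\{0,1\}^\kappa.
\]
These events have three properties.
\begin{enumerate}
\item[(a)] If the restrictions $\xi_j|_F$ are distinct, then $G(F,\vec\xi)$ has positive measure.
\item[(b)] If $G(F,\vec\xi)$ meets $G(F,\vec\eta)$, then $\vec\xi$ and $\vec\eta$ are compatible.
\item[(c)] For fixed $F$ and $m$, countably many of the events $G(F,\vec\xi)$ cover $\{0,1\}^\kappa$ up to a null set.
\end{enumerate}
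The first two are immediate. For (c), take a sequence of $m$-tuples such that all entries of all the tuples have distinct restrictions to $F$. The corresponding events are independent and have the same positive probability.

Fix $F$ and a pattern $p$. Given $f\in L(\Theta)$, call $u\in L(\kappa)$ a \emph{majorant} of $f$ if
\[
u\ge\einf_Af\quad\text{a.e. on }G(F,\vec\xi)\qquad\text{whenever $(p,\vec\xi)$ describes $A$.}
\]
The constant $\|f\|$ is a majorant. Each $(p,\vec\xi)$ describes some set, so by (c) every majorant is at least $-\|f\|$. Consequently there is a least majorant, which we denote by $\sigma_{F,p}(f)$. It is the lattice supremum, over all the pairs $A,\vec\xi$ above, of the functions equal to $\einf_Af$ on $G(F,\vec\xi)$ and to $-\|f\|$ elsewhere.

From the definition of a majorant, $\sigma_{F,p}$ is order preserving, vanishes at $0$, and commutes with adding constants. So it is $1$-Lipschitz. There are $\lambda$ pairs $(F,p)$, and hence $\sigma=(\sigma_{F,p})$ is a $1$-Lipschitz map from $L(\Theta)$ to $E(\lambda,\kappa)$.

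We claim that if $(p,\vec\xi)$ describes $A$, then
\begin{equation}\label{sandwich2}
\einf_Af\le\sigma_{F,p}(f)\le\esup_Af\qquad\text{a.e. on }G(F,\vec\xi).
\end{equation}
Only the second inequality needs proof. Let $u$ equal $\esup_Af$ on $G(F,\vec\xi)$ and $\|f\|$ elsewhere. Suppose that $(p,\vec\eta)$ describes $A'$. Off $G(F,\vec\xi)$ we certainly have $u\ge\einf_{A'}f$. If $G(F,\vec\eta)$ meets $G(F,\vec\xi)$, then $\mu_\Theta(A\cap A')>0$ by (b) and Lemma \ref{patterns}(ii), and so $\esup_Af\ge\einf_{A'}f$. Thus $u$ is a majorant, which proves the claim.

Finally, let $f,g\in L(\Theta)$ and $\ep>0$. As in Theorem \ref{isometry}, choose a set $A$ of positive measure on which $|f-g|>\|f-g\|-\ep$ and both functions have oscillation at most $\ep$. Take a description $(p,\vec\xi)$ of $A$, and a nonempty finite set $F$ on which the $\xi_j$ have distinct restrictions. By \eqref{sandwich2},
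\[
|\sigma_{F,p}(f)-\sigma_{F,p}(g)|\ge\|f-g\|-3\ep\qquad\text{a.e. on }G(F,\vec\xi).
\]
This set has positive measure by (a), so $\sigma$ is an isometry.
\end{proof}

\subsection{Proof of Theorem \ref{classification}}

(i) Suppose that $\lambda\le\lambda'$ and $\kappa\le(\kappa')^{\lambda'}$. Then $L(\kappa)$ is a subspace of $L((\kappa')^{\lambda'})$, so by Proposition \ref{random} it embeds isometrically into $X'$, with the origin fixed. Applying this in each coordinate embeds $X$ isometrically into $\ell_\infty(\lambda,X')$, which is linearly isometric to $X'$.

Conversely, suppose that $X$ embeds coarsely or uniformly into $X'$. If $\lambda>\lambda'$, then $X$ contains $\ell_\infty((\lambda')^+)$, contrary to Theorem \ref{cellularity}. So $\lambda\le\lambda'$. Next, for each $t>0$, multiples of the coordinate functions on $\{0,1\}^\kappa$ give $\kappa$ points of $X$ at mutual distance $t$. The embedding is injective on these points when $t$ is large. Hence $\kappa\le|X'|=(\kappa')^{\lambda'}$.

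(ii) If the spaces are coarsely equivalent or uniformly homeomorphic, then each embeds into the other. By (i) we get $\lambda=\lambda'$, $\kappa\le(\kappa')^\lambda$ and $\kappa'\le\kappa^\lambda$. Hence $\kappa^\lambda=(\kappa')^\lambda$.

Conversely, assume the two equalities. By (i) there is an isometry $\sigma:X\to X'$ with $\sigma(0)=0$. By Fact \ref{figiel} and the injectivity of $X$, there is a bounded linear operator $q:X'\to X$ with $q\circ\sigma=\mathrm{id}_X$. Since $X'\approx\ell_\infty(\N,X')$, Lemma \ref{split} gives $X'\sim X'\oplus X$. By symmetry $X\sim X\oplus X'$, and so $X\sim X'$. \qed

\medskip

Rosenthal \cite{R1} proved that for finite measures $\mu$ and $\nu$, the spaces $L_\infty(\mu)$ and $L_\infty(\nu)$ are linearly isomorphic if and only if $L_1(\mu)$ and $L_1(\nu)$ have the same dimension. In the infinite dimensional case, dimension means density character. The metric retains exactly the $\aleph_0$-th power of this cardinal.

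\begin{corollary}\label{sigmafinite}
Let $\mu$ and $\nu$ be $\sigma$-finite measures such that $L_1(\mu)$ and $L_1(\nu)$ are infinite dimensional, with density characters $\kappa$ and $\kappa'$. The following are equivalent.
\begin{enumerate}
\item[(i)] $L_\infty(\mu)$ and $L_\infty(\nu)$ are Lipschitz isomorphic.
\item[(ii)] $L_\infty(\mu)$ and $L_\infty(\nu)$ have the same cardinality.
\item[(iii)] $\kappa^{\aleph_0}=(\kappa')^{\aleph_0}$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may replace $\mu$ and $\nu$ by equivalent finite measures. By Rosenthal's theorem, $L_\infty(\mu)\approx L(\kappa)$. Up to a null set, $\{0,1\}^\kappa$ is a disjoint union of countably infinitely many basic cylinders, each a copy of $\{0,1\}^\kappa$. Hence $L(\kappa)$ is linearly isometric to $E(\aleph_0,\kappa)$, which has cardinality $\kappa^{\aleph_0}$. The same holds for $\nu$ and $\kappa'$, and Theorem \ref{classification} applies.
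\end{proof}

\section{Further questions}

Theorem \ref{injective} identifies the injective spaces which are Lipschitz isomorphic to $\ell_\infty$, and Theorem \ref{kernel} shows that there are others. We do not have a description of all of them. Our construction needs a linear quotient map from $\ell_\infty$, and there is none onto $c_0$, so it leaves the following test case undecided.

\begin{Question}
Is $\ell_\infty\oplus c_0$ Lipschitz isomorphic to $\ell_\infty$?
\end{Question}

By Remark \ref{CK}, being $\sigma$-linked is necessary for an embedding with distortion less than $2$. We do not know whether the restriction on the distortion matters for injective spaces.

\begin{Question}
Let $K$ be compact and extremally disconnected, and suppose that $C(K)$ is Lipschitz isomorphic to $\ell_\infty$. Must $K$ be $\sigma$-linked?
\end{Question}

\end{document}
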